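\documentclass{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Milnor symbols and torsion orders of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general hypersurface of degree at least $2m$ and dimension at least three has torsion order divisible by $m$, in every characteristic, and that the same holds in any very ample linear system which generates $2m$-jets at one point. In particular, very general hypersurfaces of degree at least four are stably irrational in characteristic two, the case left open by Hotchkiss and by B\"ohning, Graf von Bothmer, Pirutka and Zhang.
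\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ and a smooth projective $k$-variety $X$ of dimension $n$. The torsion order $\Tor(X)$ is the least positive integer $e$ for which there is a relation
\begin{equation}\label{eq:diagonal}
e\cdot\Delta_X=X\times z+Z\ \in\ \CH_n(X\times X),
\end{equation}
where $z$ is a zero-cycle and $Z$ is supported on $D\times X$ for some closed subset $D\subsetneq X$. If there is no such relation, then $\Tor(X)=\infty$, which counts as divisible by every positive integer. Retract rational varieties, and in particular stably rational ones, have torsion order $1$. Moreover, $\Tor(X)$ divides the degree of every dominant rational map $\PP^n\dashrightarrow X$, see \cite{CL,CTP,Sch21}.

The main way to show that $m$ divides $\Tor(X)$ is to find an unramified cohomology class with $\Z/m$-coefficients on a degeneration of $X$. If $m$ is a power of the characteristic $p$, then the relevant theory is logarithmic de Rham--Witt cohomology. Alexandrou and Schreieder \cite{AS} established the functoriality of refined unramified cohomology in this setting, and they point out that the earlier applications of that theory do not reach $p$-torsion in characteristic $p$. The same restriction is present in the work on the following well-known problem.

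\begin{conjecture}[see e.g.\ {\cite[\S1]{Hot}}]\label{conj}
A very general hypersurface of degree $d\geq3$ and dimension $n\geq 3$ over an uncountable algebraically closed field is not retract rational.
\end{conjecture}

Totaro \cite{Tot} combined Koll\'ar's differential forms \cite{Kol} with the specialization method of Voisin \cite{Voi} and Colliot-Th\'el\`ene--Pirutka \cite{CTP} to treat degrees above roughly $2n/3$. Schreieder \cite{Sch19} lowered this to $d\geq\log_2n+2$ in characteristic different from $2$. Under the same assumption on the characteristic, the conjecture has recently been proven in all dimensions for $d\geq5$ by Hotchkiss \cite{Hot}, and for $d=4$ by B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ}; quartics of dimension at most six go back to \cite{CTP,Tot,NO,PS,Ott}. The proofs in \cite{Hot,BBPZ} use quadratic forms and Galois cohomology modulo $2$. For divisibility by other integers $m$, the published bounds grow logarithmically with $n$: by \cite{Sch21}, it suffices that $d\geq\log_2 n+m$ and that $m$ is invertible in $k$; see \cite{LS,LZ} for refinements. The case $m=3$ of these results gives the range that was known for Conjecture \ref{conj} in characteristic $2$.

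We prove Conjecture \ref{conj} for all $d\geq4$ in every characteristic, as a case of a result that holds for all $m$ and in any ambient variety. A line bundle $\mathcal L$ on a smooth variety $Y$ \emph{generates $j$-jets} at a rational point $o$ if $H^0(Y,\mathcal L)\to\mathcal L\otimes\OO_Y/\mm_o^{j+1}$ is surjective. This holds at every point in the following examples:
\begin{enumerate}
\item $Y=\PP^{n+1}$ and $\mathcal L=\OO(d)$ with $d\geq j$.
\item $Y$ is any smooth subvariety of a projective space, such as a complete intersection or a Grassmannian, and $\mathcal L=\OO_Y(d)$ with $d\geq j$.
\item $Y$ is a product of projective spaces and $\mathcal L=\OO(d_1,\dots,d_l)$ with all $d_i\geq j$.
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $k$ be an uncountable algebraically closed field of arbitrary characteristic and let $m\geq2$ be an integer. Let $Y$ be a smooth projective $k$-variety of dimension at least $4$ and let $\mathcal L$ be a very ample line bundle on $Y$ which generates $2m$-jets at some point. Then the torsion order of a very general divisor $X\in|\mathcal L|$ is divisible by $m$.
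\end{theorem}

Taking $m=2$, we obtain the following.

\begin{corollary}\label{cor:rationality}
Let $X$ be a very general hypersurface of degree at least $4$ and dimension at least $3$ over an uncountable algebraically closed field of arbitrary characteristic. Then $\Tor(X)$ is even, and so $X$ is neither stably nor retract rational. The same holds for very general complete intersections of dimension at least $3$ for which one of the degrees is at least $4$.
\end{corollary}

For hypersurfaces, the new case is that of characteristic $2$. We prove nothing about cubics. Very general complex cubic threefolds are not stably rational by \cite{EGFS}, while Conjecture \ref{conj} remains open for cubics of dimension at least $4$.

For general $m$, Theorem \ref{thm:main} gives a bound on torsion orders which depends neither on the dimension nor on the characteristic.

\begin{corollary}\label{cor:torsion}
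Let $k$ be as above and let $X\subset\PP^{n+1}_k$ be a very general hypersurface of degree $d$, where $4\leq d\leq n+1$. Then
$$
\operatorname{lcm}(1,2,\dots,\lfloor d/2\rfloor)\ \mid\ \Tor(X)\ \mid\ d!.
$$
In particular, the degree of any dominant rational map $\PP^n\dashrightarrow X$ is divisible by all positive integers up to $d/2$. If $k$ has characteristic $p$ and $2p^a\leq d$, then $\CH_0(X_{k(X)})$ contains an element of order $p^a$.
\end{corollary}

The upper bound is due to Roitman, see \cite{CL}. It shows that no prime larger than $d$ can occur, so the range of primes in Corollary \ref{cor:torsion} is optimal up to a factor of two. For $m$ invertible in $k$, our bound $d\geq 2m$ is better than the one in \cite{Sch21} as soon as $n>2^m$.

The proof uses only one discrete valuation, which may have mixed characteristic. It therefore produces examples over small fields.

\begin{corollary}\label{cor:small-fields}
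Let $K$ be a field which is not algebraic over a finite field. Let $n\geq3$, $m\geq 2$ and $d\geq2m$. Then the smooth hypersurfaces $X\subset\PP^{n+1}_K$ of degree $d$ with $m\mid\Tor(X_{\overline K})$ are Zariski dense in their linear system. For $K=\Q$, they account for a positive proportion of all integral forms of degree $d$, ordered by the size of their coefficients.
\end{corollary}

These results rest on a general criterion, which we formulate in Milnor K-theory. Fix $m\geq 2$. For a field $E$ with a valuation $|\cdot|$ of arbitrary rank, let $T_\ast(E)$ be the quotient of the ring $K^M_\ast(E)$ by the ideal generated by $m$ and by the symbols $\{u\}$ with $|u-1|<1$. For a tuple $a=(a_i)$ in $E$ we put $|a|:=\max_i|a_i|$.

\begin{theorem}\label{thm:criterion}
Let $K$ be a discretely valued field with uniformizer $t$ and let $X$ be a smooth projective $K$-variety. Let $U\subset X$ be open, let $x_1,\dots,x_r$ with $r\geq1$ be invertible functions on $U$, and let $g:U\to\A^b_K$ be a finite morphism. Suppose that the following holds.
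\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{item:boundary} Let $E$ be a valued extension of $K$ in which $-1$ is an $m$-th power. If $P\in U(E)$ satisfies $1<|g(P)|\leq|t|^{-1}$, then $\{x_1(P),\dots,x_r(P)\}=0$ in $T_r(E)$.
\item\label{item:points} Let $L$ be a complete discretely valued extension of $K$ and let $\xi_1,\dots,\xi_r$ be non-zero elements of its residue field. Then there is a point $P\in U(L)$ with $|g(P)|\leq1$, such that each $x_i(P)$ is a unit with residue $\xi_i$.
\end{enumerate}
Then $m$ divides $\Tor(X_{\overline K})$.
\end{theorem}

Condition \ref{item:boundary} says that the symbol $\{x_1,\dots,x_r\}$ vanishes just outside the affinoid domain $|g|\leq1$. It replaces the requirement that a class is unramified and vanishes along the singularities of a degeneration. No proper model of $X$ is needed, and neither are alterations, purity or the norm residue theorem. This is why the characteristic plays no role. If $m=p^a$ is a power of the residue characteristic, then the invariant of zero-cycles that we construct takes values in the logarithmic de Rham--Witt group $W_a\Omega^r_{\kappa,\log}\simeq K^M_r(\kappa)/p^a$ of a residue field $\kappa$, see \cite{BK}.

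Several ideas are taken from earlier work. The invariant is modelled on Merkurjev's pairing \cite{Mer}, and non-proper degenerations were used in \cite{LS,LZ}. The use of a symbol which is killed by a Pfister form along the boundary, but survives because the fibration acquires a section in a limit, comes from \cite{CTO,HPT,Sch19}. Lemma \ref{lem:pfister} is a version for valued fields of Schreieder's relations for Fermat--Pfister forms \cite{Sch21}. The device of producing monomial coefficients from products of different quadratic binomials that vanish on a toric variety, with the normal coordinates scaled at different rates, is due to \cite{BBPZ}, where it is applied to Segre varieties. We apply it to toric varieties whose codimension is only linear in their dimension.

\section{Notation, conventions, and preliminaries.}

Varieties are geometrically integral. For a smooth projective variety $X$ over an arbitrary field $K$ we write $\Tor(X):=\Tor(X_{\overline K})$. This number does not change under field extension, see \cite{CL}. If $e=\Tor(X)$ is finite, then \eqref{eq:diagonal} holds over a finite extension $K'$ of $K$. Letting both sides act on zero-cycles, one sees that $e$ kills the classes of degree zero in $\CH_0(X_L)$ for every field $L\supset K'$.

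Let $Y$ and $\mathcal L$ be as in Theorem \ref{thm:main}. Choose a countable subfield $k_0\subset k$ over which $Y$, $\mathcal L$ and a basis of $H^0(Y,\mathcal L)$ are defined. A section of $\mathcal L$, defined over $k$ or over an extension of $k$, is \emph{very general} if its coordinates are algebraically independent over $k_0$. The zero scheme of such a section is a base change of the generic member of the linear system over $k_0$. It is thus a smooth variety, and its torsion order does not depend on the section.

Valuations are written multiplicatively and may have any rank. The valuation ring and the residue field of a valued field $E$ are denoted by $\OO_E$ and $\kappa_E$. A valued extension of $K$ is a valued field $E\supset K$ with $\OO_E\cap K=\OO_K$.

The residue map $\partial$ of a discrete valuation on Milnor K-theory satisfies
\begin{equation}\label{eq:residue}
\partial\{f,u_1,\dots,u_r\}=\ord(f)\{\bar u_1,\dots,\bar u_r\}\qquad\text{and}\qquad\partial(\{u\}\cdot\beta)=-\{\bar u\}\cdot\partial\beta
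\end{equation}
for units $u,u_i$. We denote norm maps by $\Nm$ and use the following three facts, which hold in any characteristic.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} If $L'/L$ is a finite extension of complete discretely valued fields, then $\partial_L\circ\Nm_{L'/L}=\Nm_{\kappa_{L'}/\kappa_L}\circ\partial_{L'}$, see \cite[\S7.4]{GS}.
\item\label{K2} If $V$ is an integral normal proper curve over a field $\kappa$ and $\beta\in K^M_\ast(\kappa(V))$, then $\sum_{c}\Nm_{\kappa(c)/\kappa}\partial_c\beta=0$, where $c$ runs through the closed points of $V$, see \cite[Proposition 2.2]{Rost}.
\item\label{K3} Let $\mathcal C$ be an excellent normal integral scheme of dimension two with function field $E$, let $c\in\mathcal C$ be a point of codimension two and let $\beta\in K^M_\ast(E)$. Then
$$
\sum_{(D,c')}\Nm_{\kappa(c')/\kappa(c)}\,\partial_{c'}\partial_D\beta=0,
$$
where $D$ runs through the prime divisors containing $c$ and $c'$ through the points above $c$ on the normalization of $D$, see \cite[Proposition 1]{Kato}.
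\end{enumerate}

The standard basis of $\Z^r$ is $e_1,\dots,e_r$, and $x^\mu:=\prod_i x_i^{\mu(i)}$ for $\mu\in\Z^r$.

\section{Proof of Theorem \ref{thm:criterion}}

Let $L$ be a complete discretely valued extension of $K$ in which $-1$ is an $m$-th power, and let $\pi$ be a uniformizer of $L$. The residue field $L(P)$ of a closed point $P\in X_L$ is again complete and discretely valued. We call $P$ \emph{bounded} if $P\in U_L$ and $|g(P)|\leq1$. For bounded $P$ we define
\begin{equation}\label{eq:rho}
\rho(P):=\Nm_{\kappa_{L(P)}/\kappa_L}\,\partial_{L(P)}\{\pi,x_1(P),\dots,x_r(P)\}\ \in\ K^M_r(\kappa_L)/m.
\end{equation}
For all other closed points we put $\rho(P):=0$, and we extend $\rho$ linearly to zero-cycles.

\begin{lemma}\label{lem:rho}
If condition \ref{item:boundary} holds, then $\rho$ descends to a homomorphism
$$
\rho:\CH_0(X_L)\longrightarrow K^M_r(\kappa_L)/m.
$$
\end{lemma}

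\begin{proof}
Let $\iota:C\to X_L$ be the normalization of an integral closed curve, let $E=L(C)$ and let $f\in E^\ast$. We have to show that $\rho(\iota_\ast\operatorname{div}f)=0$. This is clear if $C_U:=\iota^{-1}(U_L)$ is empty. Otherwise, we regard the $x_i$ and the components $g_i$ of $g$ as elements of $E$.

We call a closed point $Q\in C$ bounded if $P=\iota(Q)$ is, and we then define $\rho(Q)$ by formula \eqref{eq:rho} with $Q$ in place of $P$. By \ref{K1} and the projection formula, $\rho(Q)=[L(Q):L(P)]\cdot\rho(P)=\rho(\iota_\ast Q)$. Hence
\begin{equation}\label{eq:horizontal}
\rho(\iota_\ast\operatorname{div}f)=\sum_{Q\text{ bounded}}\ord_Q(f)\,\rho(Q).
\end{equation}

Choose a normal flat projective model $\mathcal C$ of $C$ over $\OO_L$ on which $g$ extends to a morphism $\bar g:\mathcal C\to\PP^b_{\OO_L}$. Such a model is obtained from any projective model by normalizing the closure of the graph of $g$; the normalization is finite because $\OO_L$ is excellent. Put $\mathcal C^\circ:=\bar g^{-1}(\A^b_{\OO_L})$. The generic fibre of $\mathcal C^\circ$ contains $C_U$ as a dense open subset. As $C_U\to\A^b_L$ is finite, this subset is also closed, and so the generic fibre of $\mathcal C^\circ$ equals $C_U$. It follows that a closed point of $C$ is bounded if and only if its specialization lies in $\mathcal C^\circ$.

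Consider the symbol
$$
\beta:=\{f,\pi,x_1,\dots,x_r\}\in K^M_{r+2}(E).
$$
We apply \ref{K3} at each closed point $c$ of the special fibre of $\mathcal C^\circ$, take the norm to $\kappa_L$, and add up; only finitely many terms are non-zero. The horizontal divisors which occur are the closures of the bounded points $Q$. At such a point, $\pi$ and the $x_i$ are invertible, so that $\partial_Q\beta=\ord_Q(f)\{\pi,x_1(Q),\dots,x_r(Q)\}$. The horizontal divisors therefore contribute \eqref{eq:horizontal}.

It remains to show that the contribution of each component $V$ of the special fibre which meets $\mathcal C^\circ$ vanishes modulo $m$. This contribution is the sum of the classes $\Nm_{\kappa(c')/\kappa_L}\partial_{c'}\partial_V\beta$ over those closed points $c'$ of the normalization $\tilde V$ which lie above $\mathcal C^\circ$. By \ref{K2}, it is enough to prove that
\begin{equation}\label{eq:vertical}
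\partial_{c'}\partial_V\beta\equiv0\pmod m\qquad\text{for all $c'\in\tilde V$ which do not lie above $\mathcal C^\circ$.}
\end{equation}

Fix such a point $c'$ and equip $E$ with the valuation of rank two composed of $\ord_V$ and $\ord_{c'}$. This makes $E$ a valued extension of $L$. The centre of the valuation on $\mathcal C$ is the image of $c'$, which is not in $\mathcal C^\circ$. Hence $|g|>1$. On the other hand, the generic point of $V$ lies in $\mathcal C^\circ$, so each $tg_i$ vanishes along $V$, and thus $|g|<|t|^{-1}$. Condition \ref{item:boundary}, applied to the generic point of $C$, now shows that $\beta=0$ in $T_{r+2}(E)$.

So modulo $m$, the class $\beta$ is a sum of classes $\{u\}\cdot\beta'$ with $|u-1|<1$. Such an element $u$ is a unit along $V$, and its residue $\bar u$ is a unit at $c'$ with value $1$. Using \eqref{eq:residue} twice, we get $\partial_{c'}\partial_V(\{u\}\cdot\beta')=\{1\}\cdot\partial_{c'}\partial_V\beta'=0$. This proves \eqref{eq:vertical}.
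\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
We may assume that $e=\Tor(X)$ is finite. Choose a finite extension $K'/K$ over which \eqref{eq:diagonal} holds and in which $-1$ is an $m$-th power, and extend the valuation to $K'$. Let $L$ be the completion of a rational function field in $r$ variables over $K'$ with respect to the Gauss valuation. Its residue field is a rational function field $\kappa_L=\kappa_{K'}(\xi_1,\dots,\xi_r)$.

By \ref{item:points}, there are bounded points $P_1,P_0\in U(L)$ at which $(x_1,\dots,x_r)$ reduces to $(\xi_1,\dots,\xi_r)$ and to $(1,\dots,1)$, respectively. By \eqref{eq:residue},
$$
\rho(P_1-P_0)=\{\xi_1,\dots,\xi_r\}\in K^M_r(\kappa_L)/m.
$$
This class has order $m$, because its iterated residue along $\xi_1=0,\dots,\xi_r=0$ is $1\in\Z/m$. Since $e(P_1-P_0)=0$ in $\CH_0(X_L)$, Lemma \ref{lem:rho} shows that $m$ divides $e$.
\end{proof}

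\section{Proof of Theorem \ref{thm:main}}

We will obtain Theorem \ref{thm:main} from the following statement over valued fields.

\begin{theorem}\label{thm:valued}
Let $K$ be a discretely valued field and let $m\geq 2$. Let $Y$ be a smooth projective $K$-variety of dimension $n+1\geq4$ and let $\mathcal L$ be a line bundle on $Y$ which generates $2m$-jets at a point $o\in Y(K)$. Then there is a non-empty subset $\Omega\subset H^0(Y,\mathcal L)$, open in the topology defined by the valuation, with the following property: if the zero scheme $X$ of a section in $\Omega$ is a smooth variety, then $m\mid\Tor(X)$.
\end{theorem}

The proof needs three lemmas. The first says that a non-zero symbol prevents cancellation in certain sums.

\begin{lemma}\label{lem:pfister}
Let $E$ be a valued field in which $-1$ is an $m$-th power, and let $x_1,\dots,x_r\in E^\ast$ satisfy $\{x_1,\dots,x_r\}\neq0$ in $T_r(E)$. Suppose that $\mu_1,\dots,\mu_l\in\Z^r$ are congruent modulo $m$ to pairwise distinct elements of $\{0,1\}^r$. Then for all $b_1,\dots,b_l\in E$,
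$$
\Big|\sum_ix^{\mu_i}b_i^m\Big|=\max_i|x^{\mu_i}b_i^m|.
$$
\end{lemma}

\begin{proof}
Absorbing $m$-th powers into the $b_i$, we may assume that $\mu_i\in\{0,1\}^r$. We compute in $T_\ast(E)$, where $\{-1\}=0$ and hence $\{a,a\}=0$ for all $a\in E^\ast$. The classes $\alpha_j:=\{x_1,\dots,x_j\}$ with $0\leq j\leq r$ are non-zero. Consider a sum
$$
A=\sum_{\mu\in\{0,1\}^j}x^\mu b_\mu^m
$$
in which only $x_1,\dots,x_j$ occur and not all $b_\mu$ vanish. We show by induction on $j$ that $|A|=\max_\mu|x^\mu b_\mu^m|$ and that $\alpha_j\cdot\{A\}=0$. For $j=0$, $A$ is an $m$-th power and both claims are clear.

For $j>0$, write $A=A'+x_jA''$, where $A'$ and $A''$ are sums of the same kind for $j-1$. If all coefficients of $A'$ or all coefficients of $A''$ vanish, then both claims follow from the induction hypothesis and $\{x_j,x_j\}=0$. Otherwise $A'$ and $A''$ are non-zero, and we put $u:=x_jA''/A'$. By induction,
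$$
\alpha_{j-1}\cdot\{-u\}=\alpha_{j-1}\cdot\{x_j\}=\alpha_j\neq0.
$$
So $\{-u\}\neq0$ in $T_1(E)$, which excludes $|1+u|<1$. Hence $|1+u|=\max(1,|u|)$. As $A=A'(1+u)$, this gives the first claim. The second follows from the Steinberg relation:
$$
\alpha_j\cdot\{A\}=\alpha_j\cdot\{A'\}+\alpha_{j-1}\cdot\{-u,1+u\}=0.\qedhere
$$
\end{proof}

The second lemma provides the polynomials of degree $2m$ from which the equation of $X$ will be assembled.

\begin{lemma}\label{lem:polynomials}
Let $n\geq3$ and $m\geq2$. There are variables $x_1,\dots,x_r,y_1,\dots,y_s$ with $r,s\geq 1$ and $r+s=n+1$, elements $\sigma_1,\dots,\sigma_s$, each of which is zero or a Laurent monomial in $x$, and polynomials
$$
H_1,\dots,H_s,\ \Gamma,\ \Phi\in\Z[x,y]
$$
of degree at most $2m$ with the following properties. Put $\eta_j:=y_j-\sigma_j$ and consider the ideals $J_j:=(\eta_1,\dots,\eta_j)$ and $J:=J_s$ of $\Z[x^{\pm1},y]$, where $J_0=0$.
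\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{P1} $H_j\equiv x^{\mu_j}\eta_j^m$ modulo $\eta_j^mJ+J_{j-1}J_j^{m-1}$ for some $\mu_j\in\Z^r$.
\item\label{P2} $\Gamma\equiv x^\gamma\eta_a$ modulo $\eta_aJ$ for some $\gamma\in\Z^r$ and some index $a$.
\item\label{P3} $\Phi\equiv\sum_ix^{\nu_i}\phi_i^m$ modulo $J$, where $\nu_i\in\Z^r$ and $\phi_i=\sum_{\lambda\in S_i}x^\lambda$ for a non-empty subset $S_i$ of $\{0,1\}^r$ or of $\{0,-1\}^r$.
\item\label{P4} The $\mu_j$ and the $\nu_i$, taken together, are congruent modulo $m$ to pairwise distinct elements of $\{0,1\}^r$.
\item\label{P5} We have $m\gamma=\mu_a+(m-1)\theta$ for a point $\theta\in\Z^r$ in the interior of the convex hull of $\mathcal N:=\bigcup_i(\nu_i+mS_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are three kinds of variables $y_j$, called $u_i$, $w_i$ and $z_i$. They are ordered as $u_1,u_2,\dots,w_1,w_2,\dots,z_1,z_2,\dots$, and the associated data are as follows.
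$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
y&\sigma&H&\mu\\\hline
u_1&x_1x_2&(u_1-x_1x_2)^m&0\\
u_i\ (i\geq2)&x_ix_{i+1}&(u_i-x_ix_{i+1})^{m-1}(x_{i-1}u_i-x_{i+1}u_{i-1})&e_{i-1}\\
w_i&x_i^{-1}&(x_iw_i-1)^{m-2}(u_iw_i-x_{i+1})(u_{i-1}w_i-x_{i-1})&e_{i-1}+me_i+e_{i+1}\\
z_i&0&M_iz_i^m&\omega_i
\end{array}
$$
Here $M_i$ is a monomial of degree at most $2$ in $x$ and $u$, to be specified below, and $\omega_i$ is defined by $M_i\equiv x^{\omega_i}$ modulo $J$. All polynomials $H$ have degree at most $2m$. Writing $\eta(y)$ for the element $\eta_j$ which belongs to a variable $y$, we have
\begin{align*}
x_{i-1}u_i-x_{i+1}u_{i-1}&=x_{i-1}\,\eta(u_i)-x_{i+1}\,\eta(u_{i-1}),\\
x_iw_i-1&=x_i\,\eta(w_i),\\
u_iw_i-x_{i+1}&=x_ix_{i+1}\,\eta(w_i)+w_i\,\eta(u_i),\\
u_{i-1}w_i-x_{i-1}&=x_{i-1}x_i\,\eta(w_i)+w_i\,\eta(u_{i-1}).
\end{align*}
This proves \ref{P1}. We now say which variables are used, and we define $\Gamma$ and $\Phi$. In each case the degree bounds, \ref{P2} and \ref{P3} can be read off from the formulas, so that only \ref{P4} and \ref{P5} need to be checked.

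\smallskip
\emph{Case 1: $n=3,4$.} Let $r=2$. We use $u_1$ and $z_1$ with $M_1=x_1$. If $n=4$, we also use $z_2$ with $M_2=x_1x_2$. Put
$$
\Gamma=x_1x_2^{m-1}z_1,\qquad\Phi=x_2(1+x_1+x_2+u_1)^m.
$$
The exponents $\mu_j$ are $0$, $e_1$ and possibly $e_1+e_2$, while $\nu_1=e_2$. This gives \ref{P4}. We have $y_a=z_1$, $\gamma=(1,m-1)$ and $\theta=(1,m)$. The convex hull of $\mathcal N$ is $[0,m]\times[1,m+1]$, and so \ref{P5} holds.

\smallskip
\emph{Case 2: $5\leq n\leq13$.} Let $r=3$ if $n\leq8$ and $r=4$ otherwise. We use $u_1,\dots,u_{r-1}$ and $z_1,\dots,z_l$, where $l=n+2-2r$. Then $1\leq l\leq2^r-r-1$, so we may choose distinct vectors $\omega_1,\dots,\omega_l\in\{0,1\}^r$, each with at least two non-zero entries, such that $\omega_1=(1,\dots,1)$. Suitable monomials $M_i$ exist: this is clear if $\omega_i$ has two non-zero entries, and in the other cases we take $u_1x_3$, $u_1x_4$, $x_1u_3$, $x_2u_3$ or $u_1u_3$. Put
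$$
\Gamma=M_1z_1,\qquad\Phi=(x_{r-1}+x_r)\Big(1+\sum_{i=1}^rx_i+\sum_{i=1}^{r-1}u_i\Big)^m.
$$
The exponents $\mu_j$ are $0,e_1,\dots,e_{r-2}$ and the $\omega_i$, while $\nu_1=e_{r-1}$ and $\nu_2=e_r$. This gives \ref{P4}.

We have $y_a=z_1$ and $\gamma=\theta=(1,\dots,1)$. Let $\Pi$ be the convex hull of $S_1=S_2$, that is, of $0$, the $e_i$ and the $e_i+e_{i+1}$ with $i<r$. The convex hull of $\mathcal N$ contains $\frac12(\nu_1+\nu_2)+m\Pi$, and $m\Pi\supset2\Pi$. So it suffices to show that $v:=\frac12\theta-\frac14(\nu_1+\nu_2)$ lies in the interior of $\Pi$. We have
\begin{align*}
4v&=(2,1,1)=0+e_1+(e_1+e_2)+e_3&&\text{if }r=3,\\
8v&=(4,4,2,2)=3(e_1+e_2)+e_1+e_2+(e_3+e_4)+e_3+e_4&&\text{if }r=4.
\end{align*}
In both cases this expresses $v$ as a convex combination, with positive coefficients, of points of $\Pi$ whose affine span is $\mathbb R^r$. Hence \ref{P5} holds.

\smallskip
\emph{Case 3: $n\geq14$.} Write $n+1=3r+l$ with $r\geq5$ and $0\leq l\leq2$. We use $u_1,\dots,u_r$, $w_1,\dots,w_r$ and $z_1,\dots,z_l$ with $M_i=x_{i+1}x_{i+2}$. The indices of $x$, $u$ and $e$ in the above formulas are read modulo $r$. Put
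$$
\Gamma=u_1-x_1x_2,\qquad\Phi=x_1x_2\Big(1+\sum_{i=1}^rx_i\Big)^m+x_r\Big(1+\sum_{i=1}^rw_i\Big)^m.
$$
Modulo $m$, the variables $u_i$ give the exponents $0,e_1,\dots,e_{r-1}$, the $w_i$ give $e_{i-1}+e_{i+1}$, and the $z_i$ give at most $e_2+e_3$ and $e_3+e_4$. Moreover, $\nu_1=e_1+e_2$ and $\nu_2=e_r$. Since $r\geq5$, the $r$ pairs $\{i-1,i+1\}\subset\Z/r$ are distinct and none of them consists of neighbours. This gives \ref{P4}.

We have $y_a=u_1$ and $\gamma=\theta=0$. For \ref{P5} we must show that every non-zero linear form $\ell$ on $\mathbb R^r$ takes a positive value on $\mathcal N$. Choose $i$ such that $\ell(e_i)$ is minimal. If $\ell(e_i)<0$, then $\ell(\nu_2-me_i)\geq(1-m)\ell(e_i)>0$. Otherwise all $\ell(e_j)$ are non-negative and one of them is positive, and for that index $\ell(\nu_1+me_j)>0$.
\end{proof}

We fix data as in Lemma \ref{lem:polynomials} and return to the setting of Theorem \ref{thm:valued}. Let $R=\OO_K$ and let $t$ be a uniformizer. With new variables $\zeta_1,\dots,\zeta_s$ we define
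\begin{equation}\label{eq:G}
G_0:=\sum_ix^{\nu_i}\phi_i^m+\sum_jx^{\mu_j}\zeta_j^m\qquad\text{and}\qquad G:=G_0+t^{-1}x^\gamma\zeta_a.
\end{equation}
The third lemma says that sections of $\mathcal L$ approximate $G$ arbitrarily well in suitable coordinates. The auxiliary variables $q_i$ in its statement are not needed if $Y=\PP^{n+1}$.

\begin{lemma}\label{lem:approximation}
There are an integer $c\geq0$ and a finite set $\mathcal M$ of monomials in $x^{\pm1}$, $\zeta$ and $q=(q_1,\dots,q_c)$, such that for every $N\geq1$ there is a non-empty open subset $\Omega\subset H^0(Y,\mathcal L)$ with the following property. The zero scheme of any section in $\Omega$ has an open subscheme $U$ with a closed embedding
$$
(x,\zeta,q):U\hookrightarrow\Gm^r\times\A^s\times\A^c,
$$
and there are $R$-linear combinations $h_0,\dots,h_{c+1}$ of the monomials in $\mathcal M$, such that the equations
\begin{equation}\label{eq:U}
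G=t^Nh_0,\qquad q_i=t^Nh_i\quad(1\leq i\leq c)
\end{equation}
hold on $U$ and define $U$ on the locus where $1+t^Nh_{c+1}\neq0$.
\end{lemma}

\begin{proof}
Choose an affine neighbourhood $Y^\circ$ of $o$, a trivialization of $\mathcal L$ on $Y^\circ$, and a closed embedding $Y^\circ\subset\A^{n+1}\times\A^c$ with coordinates $(\tilde p,\tilde q)$, such that $o$ is the origin, $\tilde p$ is a system of local parameters at $o$, and $\tilde q_i\in\mm_o^2$. Then equations $\tilde q_i=Q_i(\tilde p,\tilde q)$ hold on $Y^\circ$, where the polynomials $Q_i$ have no terms of degree less than $2$. These $c$ equations define a scheme which is smooth of dimension $n+1$ at the origin. They therefore define $Y^\circ$ on an open set $D\neq0$, where $D$ is a polynomial with $D(0)=1$.

By assumption, for each monomial $\tilde p^\lambda$ of degree $\deg\lambda\leq2m$ there is a section $f_\lambda$ of $\mathcal L$ whose restriction to $Y^\circ$ is $\tilde p^\lambda+B_\lambda(\tilde p,\tilde q)$, where the polynomial $B_\lambda$ has no terms of degree less than $2m+1$. We also fix polynomials which represent a basis of $H^0(Y,\mathcal L)$ on $Y^\circ$. Let $\delta\geq2m$ bound the degrees of all polynomials chosen so far. Let $\mathcal M$ consist of the monomials of $G$ and of all non-zero products of at most $\delta$ of the elements $x_i,\sigma_j,\zeta_j,q_i$.

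Now let $N\geq1$. Put $\epsilon_j:=t^{(N+1)(s+1-j)}$ and
$$
F:=\Phi+t^{-1}\epsilon_a^{-1}\Gamma+\sum_j\epsilon_j^{-m}H_j\in K[x,y],
$$
a polynomial of degree at most $2m$. Where the $x_i$ are invertible, we change coordinates by
\begin{equation}\label{eq:substitution}
y_j=\sigma_j+\epsilon_j\zeta_j,\qquad\text{that is,}\qquad\eta_j=\epsilon_j\zeta_j.
\end{equation}
All $\epsilon_j$, and all quotients $\epsilon_i/\epsilon_j$ with $i<j$, are divisible by $t^{N+1}$. By \ref{P1}--\ref{P3}, $F-G$ is thus $t^N$ times an $R$-linear combination of monomials in $\mathcal M$.

Write $F=\sum_\lambda a_\lambda p^\lambda$ with $p=(x,y)$. For $\epsilon\in K^\ast$ we consider the section
$$
f:=\sum_\lambda a_\lambda\epsilon^{-\deg\lambda}f_\lambda
$$
and the coordinates given by $\tilde p=\epsilon p$ and $\tilde q=\epsilon q$. On $Y^\circ$ we then have
$$
f=F(p)+\sum_\lambda a_\lambda\epsilon^{-\deg\lambda}B_\lambda(\epsilon p,\epsilon q)\qquad\text{and}\qquad q_i=\epsilon^{-1}Q_i(\epsilon p,\epsilon q).
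$$
The coefficients of the sum over $\lambda$, of $\epsilon^{-1}Q_i(\epsilon p,\epsilon q)$ and of $D(\epsilon p,\epsilon q)-1$ tend to zero with $\epsilon$. We fix $\epsilon$ such that they all lie in $t^NR$. Every section in a sufficiently small neighbourhood $\Omega$ of $f$ is then represented on $Y^\circ$ by the sum of $F$ and a polynomial in $p,q$ of degree at most $\delta$ with coefficients in $t^NR$. We let $U$ be the part of its zero scheme which lies in $Y^\circ$ and on which $x_1\cdots x_r\neq0$. The substitution \eqref{eq:substitution} now gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:valued}]
Let $g:\Gm^r\times\A^s\times\A^c\to\A^b$ be the morphism with components
$$
t^2x^{\nu-\theta}\quad(\nu\in\mathcal N),\qquad t^2x^{\mu_j-\theta}\zeta_j^m\quad(1\leq j\leq s),\qquad q_i\quad(1\leq i\leq c).
$$
By \ref{P5}, each $\pm e_i$ is a linear combination of the vectors $\nu-\theta$ with non-negative rational coefficients. So a positive power of each $x_i^{\pm1}$ is a product of monomials $x^{\nu-\theta}$. This has two consequences. Firstly, the $x_i^{\pm1}$, and then also the $\zeta_j$, are integral over $K[g]$. Hence $g$ is finite. Secondly, for each monomial $M$ in $x^{\pm1},\zeta,q$ there is an integer $C$, such that $|M|\leq|t|^{-C}$ at all points with $|g|\leq|t|^{-1}$ in all valued extensions of $K$.

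Neither $g$ nor the finite set $\mathcal M$ of Lemma \ref{lem:approximation} depends on $N$. We can therefore choose $N\geq1$ such that
\begin{equation}\label{eq:N}
|t^NM|\leq\min(1,|x^\theta|)\qquad\text{for all $M\in\mathcal M$, whenever $|g|\leq|t|^{-1}$.}
\end{equation}
Let $\Omega$ be the open set which Lemma \ref{lem:approximation} provides for this $N$. Let $X$ be the zero scheme of a section in $\Omega$, assumed to be a smooth variety, and let $U\subset X$ be as in that lemma. The restriction of $g$ to $U$ is finite and the $x_i$ are invertible on $U$. We check the two conditions of Theorem \ref{thm:criterion}.

Let $E$ and $P\in U(E)$ be as in condition \ref{item:boundary}; we evaluate all functions at $P$. By \eqref{eq:U} and \eqref{eq:N},
\begin{equation}\label{eq:G-small}
|G|\leq|x^\theta|\qquad\text{and}\qquad|q_i|\leq1.
\end{equation}
Let $\Lambda$ be the maximum of the values $|x^\nu|$ with $\nu\in\mathcal N$ and of the values $|x^{\mu_j}\zeta_j^m|$. Since $|g|>1$ and $|q_i|\leq1$, we have
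\begin{equation}\label{eq:Lambda}
|x^\theta|<|t|^2\Lambda.
\end{equation}
Suppose that $\{x_1,\dots,x_r\}\neq0$ in $T_r(E)$. Lemma \ref{lem:pfister}, applied to $\phi_i$ or to $x_1\cdots x_r\phi_i$, gives $|\phi_i|=\max_{\lambda\in S_i}|x^\lambda|$. By \ref{P4}, the same lemma applies to the sum $G_0$ in \eqref{eq:G}, and we find that $|G_0|=\Lambda$. On the other hand, \ref{P5}, \eqref{eq:Lambda} and $m\geq2$ imply
$$
|t^{-1}x^\gamma\zeta_a|^m=|t|^{-m}\,|x^{\mu_a}\zeta_a^m|\,|x^\theta|^{m-1}<|t|^{m-2}\Lambda^m\leq\Lambda^m.
$$
Hence $|G|=\Lambda>|x^\theta|$, which contradicts \eqref{eq:G-small}. This proves \ref{item:boundary}.

Let now $L$ and $\xi_1,\dots,\xi_r$ be as in condition \ref{item:points}. We give $x_i$ the value of a lift of $\xi_i$ to $\OO_L$, and we put $\zeta_j=0$ for $j\neq a$. After multiplying its first equation by $t$, \eqref{eq:U} becomes a system of $c+1$ polynomial equations over $\OO_L$ in the unknowns $\zeta_a,q_1,\dots,q_c$. Its reduction to $\kappa_L$ is
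$$
\xi^\gamma\zeta_a=0,\qquad q_1=\dots=q_c=0.
$$
By Hensel's lemma, the system has a solution in $\OO_L$. At this solution $1+t^Nh_{c+1}$ is a unit, so it is a point $P\in U(L)$. All coordinates of $P$ are integral and the $x_i$ are units, so that $|g(P)|\leq1$. This proves \ref{item:points}, and Theorem \ref{thm:criterion} shows that $m\mid\Tor(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Theorem \ref{thm:valued} over $K=k(t)$ with the $t$-adic valuation. Choose $f_0\in\Omega$. Its coordinates lie in $k_1(t)$ for a countable field $k_1$ with $k_0\subset k_1\subset k$, where $k_0$ is as in Section 2. As $k$ is uncountable, there is a section $f_1\in H^0(Y,\mathcal L)$ whose coordinates are algebraically independent over $k_1$. For large $l$, the section $f_0+t^lf_1$ lies in $\Omega$. Its coordinates are algebraically independent over $k_1(t)$, and so it is very general. Its zero scheme is thus a smooth variety, whose torsion order is divisible by $m$. Since all very general sections give the same torsion order, the theorem follows.
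\end{proof}

\section{Applications}

It remains to derive the three corollaries of the introduction.

\subsection{Hypersurfaces and complete intersections}

\begin{proof}[Proof of Corollary \ref{cor:rationality}]
Let $X$ be cut out by forms $f_1,\dots,f_l$ whose coefficients are algebraically independent over the prime field, and suppose that $d=\deg f_l\geq4$. Let $Y$ be the zero scheme of $f_1,\dots,f_{l-1}$; for $l=1$ this is the ambient projective space. Then $Y$ is a smooth variety of dimension at least $4$, and the line bundle $\OO_Y(d)$ is very ample and generates $4$-jets. All its sections are restrictions of forms of degree $d$, and so $f_l|_Y$ is very general, where we take for $k_0$ the field generated by the coefficients of $f_1,\dots,f_{l-1}$. Theorem \ref{thm:main} with $m=2$ shows that $\Tor(X)$ is even.
\end{proof}

\subsection{Torsion orders of Fano hypersurfaces}

\begin{proof}[Proof of Corollary \ref{cor:torsion}]
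We have $n\geq3$, and $\OO(d)$ generates $2m$-jets for every $m\leq d/2$. So the lower bound follows from Theorem \ref{thm:main}. For the upper bound and for the fact that $\Tor(X)$ divides the degree of a unirational parametrization, see \cite{CL,Sch21}. Finally, let $\delta_X\in X(k(X))$ be the generic point and let $x\in X(k)$. By the localization sequence, $\Tor(X)$ is the order of $\delta_X-x$ in $\CH_0(X_{k(X)})$. If $2p^a\leq d$, then this order is finite and divisible by $p^a$, so a multiple of $\delta_X-x$ has order $p^a$.
\end{proof}

\subsection{Examples over small fields}

\begin{proof}[Proof of Corollary \ref{cor:small-fields}]
The field $K$ contains $\Q$ or $\mathbb F_p(t)$, and torsion orders do not change under field extension. We may thus assume that $K$ is one of these two fields, equipped with a $p$-adic or with the $t$-adic valuation, respectively. Apply Theorem \ref{thm:valued} to $Y=\PP^{n+1}_K$ and $\mathcal L=\OO(d)$. The resulting set $\Omega$ is non-empty and open for the valuation topology, hence Zariski dense. Its intersection with the Zariski open set of forms which define smooth hypersurfaces is still dense. This proves the first assertion.

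Let $K=\Q$. After multiplying $\Omega$ by a non-zero integer, we may assume that it contains an integral form $f$. It then contains all integral forms which are congruent to $f$ modulo a fixed power of $p$. These forms have positive density, whereas the forms which define singular hypersurfaces lie in a proper closed subset and have density zero.
\end{proof}

\end{document}
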